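# Gaussian fluctuations and moderate deviations for the Euclidean minimum matching in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the length of the minimum perfect matching of $n$ uniform points in $[0,1]^d$ satisfies a central limit theorem in every dimension $d\ge3$. We also obtain variance asymptotics with a positive constant, and moderate deviations in the whole range below the large deviation scale. Following Tsirelson, we split the length into independent pieces and an error with small exponential moments. The error is controlled by a uniqueness theorem for the law of the infinite-volume minimum matching, valid for all $d\ge2$.

## 1. Introduction

For even $n$, let $\mathsf M_n$ be the least total Euclidean length of a perfect matching of $n$ independent uniform points in $[0,1]^d$, $d\ge2$.

### Previous results

It is classical that $\mathbb E\mathsf M_n\sim\beta_dn^{1-1/d}$ with $\beta_d>0$, and that the same holds for a Poisson number of points [17].

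Rhee [11] and Talagrand [14, §11.5] bounded the variance by $n^{1-2/d}$ up to logarithmic factors. Feng [4] recently removed the logarithms. Chatterjee [3] proved a lower bound of this order for a class of sampling laws that does not include the uniform law.

The central limit theorem was posed in [2, §5] for the square, and for general $d$ it is described in [3, §2.1] as out of reach. Su [13] recently proved it for $d=2$, together with the planar travelling salesman problem. That proof compares the cost $r^{d-1}$ of cutting out a cube of side $r$ with the fluctuation size $r^{d/2}$. These agree only when $d=2$.

In general dimension, Krishnan and Ray [7] proved uniqueness and a central limit theorem for the ground state of the monomer–dimer model on $\mathbb Z^d$. There the weights are independent, and a vertex may stay unmatched at a local price. Neither feature is present here.

To my knowledge, neither a limit law nor variance asymptotics for $\mathsf M_n$ was known for any $d\ge3$.

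### New results

**Theorem 1.** Let $d\ge3$. There is $\tau=\tau_d\in(0,\infty)$ such that
$$\mathsf Z_n=\frac{\mathsf M_n-\mathbb E\mathsf M_n}{\tau\, n^{1/2-1/d}}$$
has the following properties as $n\to\infty$.

1. $\operatorname{Var}\mathsf Z_n\to1$.
2. $\mathsf Z_n$ converges in law to the standard normal distribution.
3. If $c_n\to\infty$ and $c_n=o(\sqrt n)$, then $c_n^{-2}\log\mathbb P(\pm\mathsf Z_n\ge c_n)\to-\tfrac12$.

Theorem 1 is deduced from a statement about exponential moments. Take a unit-intensity Poisson process in a cube of volume $n$. Let $N$ be its number of points and $F$ its minimum matching length, a corner of the cube being added if $N$ is odd.

**Theorem 2.** Let $d\ge3$ and $\alpha=(1-1/d)\beta_d$. For all real $b_1,b_2$,
$$\lim_{n\to\infty,\ \lambda\to0}\frac1{n\lambda^2}\log\mathbb E\,e^{\lambda(b_1(F-\mathbb EF)+b_2(N-n))}=\frac{\tau^2b_1^2+(\alpha b_1+b_2)^2}2 .$$
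No relation between $n$ and $\lambda$ is required.

Holroyd, Janson and Wästlund [6] proved that stationary, locally optimal matchings of the Poisson process exist. We show that the finite-volume minimizers converge.

**Theorem 3.** Let $d\ge2$. Take a unit-intensity Poisson process in a cube $Q$, together with any independent finite set $\zeta$ outside $Q$, and correct the parity at a corner. As the side of $Q$ tends to infinity, the minimum matching seen from a uniform point of $Q$ converges locally in law. The limit does not depend on the choice of the sets $\zeta$.

We obtain no rate of convergence. We prove uniqueness of the limit in law, and do not prove that the limiting matching is a function of the points.

### Method

The plan comes from Tsirelson's work on random fields [15]; see also [16]. He writes the quantity of interest as a sum of independent copies of a smaller quantity, plus an error with small exponential moments. A two-sided Hölder inequality with exponent near one then gives quadratic asymptotics for the logarithmic moment generating function. Normality and moderate deviations follow together. Proposition 13 is such a splitting for the matching length.

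To control the error we must show that the surroundings of a large cube do not affect its fluctuations. We superimpose two infinite-volume optimal matchings, in the spirit of the metastate arguments of [1, 10, 7]. They differ along infinite alternating paths. Two such paths cannot coexist, because defects created on one could be repaired along the other at no average cost. If there is exactly one, then inserting two distant points exchanges the two matchings between these points, which forces the two matchings to have the same law.

We use the Mecke formula and the Poisson Poincaré inequality [8]. The latter says that $\operatorname{Var}H(\xi)\le t\int\mathbb E(H(\xi\cup\{x\})-H(\xi))^2dx$ for a Poisson process $\xi$ of intensity $t$. We also use the mass transport principle. In particular, the Palm measure of a stationary marked point process is invariant under the shift induced by any translation-equivariant bijection of its points [5].

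## 2. Preliminaries

The letter $C$ denotes constants depending only on $d$, unless indicated otherwise. We write $\oplus$ for symmetric difference and identify a point with a singleton. Thus $T\oplus x$ is $T$ with $x$ inserted or removed. An *even set* is a finite subset of $\mathbb R^d$ of even cardinality, and $\mathrm m(S)$ is its minimum matching length.

For a finite multiset $E$ of edges, $|E|$ is its total length and $\partial E$ its set of odd-degree vertices. Decomposing $E$ into paths and cycles gives
$$\mathrm m(\partial E)\le|E|,\qquad\text{hence}\qquad \mathrm m(S\oplus S')\le \mathrm m(S)+\mathrm m(S').$$
Repeatedly matching the closest pair gives
$$\mathrm m(S)\le Cr(\#S)^{1-1/d}\quad\text{if $S$ lies in a cube of side $r$.}\tag{1}$$

Given a point $o$, put $F_o(T)=\mathrm m(T)$ for even $T$ and $F_o(T)=\mathrm m(T\oplus o)$ for odd $T$. Then
$$F_o(T\oplus o)=F_o(T),\qquad |F_o(T\oplus S)-F_o(T)|\le \mathrm m(S)\quad(S\text{ even}).\tag{2}$$

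A matching is *locally optimal* if each finite subset of it is a minimum matching of its own vertices. For two edges $xx'$ and $yy'$ of such a matching,
$$|x'-x|+|y'-y|\le 2|x-y|+|(x'-x)-(y'-y)|.$$
If the vectors $x'-x$ and $y'-y$ make an angle of at most $60^\circ$, the last term is at most the longer length. The shorter edge then has length at most $2|x-y|$. Consequently:

**(L)** In a locally optimal matching, a set of diameter at most $R/2$ contains at most $C$ points whose edges are longer than $R$.

So such points have density at most $CR^{-d}$. We also use the following elementary fact.

**(N)** If $d\ge2$ and $p\ne q$, every level set of $z\mapsto|z-p|-|z-q|$ is Lebesgue-null.

## 3. Uniqueness in law

In this section $d\ge2$. Let $\theta_x$ be the translation taking $x$ to the origin, and let $B_r=[-r,r]^d$ for integers $r$. The points $X_r,X_r'$ are independent, uniform in $B_r$, and independent of everything else.

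### 3.1 States

Let $\mathcal F$ be the set of real functions $f$ on even sets such that
$$f(\emptyset)=0,\qquad |f(S)-f(S')|\le\mathrm m(S\oplus S').$$
It is compact and metrizable under pointwise convergence. The number $f(S)$ represents the change in optimal length when the point configuration is modified by $S$. Write
$$f(x,y)=f(x\oplus y),\qquad f^S(S')=f(S\oplus S')-f(S).$$
For $\omega=(\eta,f_1,\dots,f_k)$, with $\eta$ locally finite and $f_i\in\mathcal F$, put $\omega^S=(\eta\oplus S,f_1^S,\dots,f_k^S)$.

We say that $f$ *calibrates* a perfect matching $M$ of $\eta$ if $f(\partial E)=-|E|$ for every finite $E\subset M$. Such an $M$ is locally optimal, because $f\ge-\mathrm m$.

A **state** is a random $\omega=(\eta,f_1,\dots,f_k)$ with translation-invariant law such that:

- $\eta$ is a unit-intensity Poisson process;
- almost surely each $f_i$ calibrates a perfect matching $M_i$ of $\eta$;
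- for every measurable $\varphi\ge0$,
$$\mathbb E\sum_{x\ne y\in\eta}\varphi(\omega,x,y)=\iint\mathbb E\,\varphi(\omega^{x\oplus y},x,y)\,dx\,dy.\tag{3}$$

Identity (3) passes to weak limits. Indeed, it suffices to test bounded continuous $\varphi$ with compact support in $(x,y)$, and the Poisson marginal gives uniform integrability. It also has the following immediate consequence.

**(P)** Let $\mathcal B$ be a Borel set of pairs $(\omega,z)$. Suppose that $\{z:(\omega^{y\oplus z},z)\in\mathcal B\}$ is null for every $\omega$ and every $y\notin\eta$. Then, in a state, almost surely no $z\in\eta$ has $(\omega,z)\in\mathcal B$.

Call a pair $zp$ of points of $\eta$ *saturated* for $f$ if $f(z,p)=-|z-p|$. In $\omega^{y\oplus z}$ this reads $f(y,p)-f(y,z)=-|z-p|$. If both $zp$ and $zq$ are saturated there, then
$$|z-p|-|z-q|=f(y,q)-f(y,p).$$
By (N) and (P), almost surely no point belongs to two saturated pairs. Thus a state is almost surely *regular*: the saturated pairs of each $f_i$ form a perfect matching calibrated by $f_i$. In particular, $M_i$ is a measurable, equivariant function of $(\eta,f_i)$.

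Now fix a state $(\eta,f_1,f_2)$. For finite $E\subset M_1\oplus M_2$ define the signed length $s(E)=|E\cap M_2|-|E\cap M_1|$. Calibration and the Lipschitz property give
$$f_1(\partial E)\le s(E),\qquad f_2(\partial E)\le-s(E).\tag{4}$$
A finite cycle in $M_1\oplus M_2$ would have $s(E)=0$. By (N), a Poisson process almost surely contains no cycle with zero alternating length. Hence all components of $M_1\oplus M_2$ are doubly infinite paths, which we call *lines*.

A *primitive* on an oriented line $(v_j)_{j\in\mathbb Z}$ is a function $u$ with $u(v_{j+1})-u(v_j)=s(\{v_jv_{j+1}\})$.

### 3.2 There is at most one line

**Lemma 4.** Even with additional randomness, there is no choice, jointly stationary with $\omega$, of a family of oriented lines and a primitive on each of them, unless the family is almost surely empty.

*Proof.* Call a line *balanced* if
$$\frac1k\sum_{j=1}^k\delta_{u(v_j)}\qquad\text{and}\qquad\frac1k\sum_{j=1}^k\delta_{u(v_{-j})}$$
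converge weakly to the same probability measure on $\mathbb R$. This property does not depend on the orientation, the indexing or the primitive.

Given a stationary choice, the sequence $(u(v_j))$ is stationary under the Palm measure of the vertices of the chosen lines. By Birkhoff's theorem these lines are balanced. So it suffices to show that almost surely no line is balanced.

We use (P). Fix $\omega$, $y\notin\eta$, and distinct $p,q\in\eta\oplus y$. Let $A$ be the set of $z\notin\eta\oplus y$ such that $\omega^{y\oplus z}$ is regular and $z$ lies on a balanced line of it, with partners $p$ in $M_1$ and $q$ in $M_2$.

Take $z,z'\in A$, and let $vw\ne zp$ be an edge of $M_1(\omega^{y\oplus z})$. Calibration gives
$$f_1(y\oplus p\oplus v\oplus w)=f_1(y\oplus p)-|v-w|,$$
a relation that does not involve $z$. Therefore
$$f_1^{y\oplus z'}(z'\oplus p\oplus v\oplus w)=-|z'-p|-|v-w|.$$
By the Lipschitz property, $vw$ is saturated for $f_1^{y\oplus z'}$. The same argument applies to $M_2$. Hence moving $z$ to $z'$ changes no edges except the two at $z$.

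Keep the primitive fixed on the half-line starting at $p$. On the other half-line it is shifted by
$$(|z'-q|-|z'-p|)-(|z-q|-|z-p|).$$
Both lines are balanced, and no probability measure on $\mathbb R$ is invariant under a nonzero shift. So this number is zero, and $A$ is null by (N). There are countably many pairs $p,q$, so (P) applies. ∎

This use of a local change to disturb an asymptotic property is in the spirit of [9]. The next lemma is a standard form of the fact that tight cocycles are coboundaries [12].

**Lemma 5.** Let $\mathbb Z$ or $\mathbb R^d$ act measurably on a standard probability space by measure-preserving maps $\theta_x$. Let $c$ be a measurable real cocycle, so that $c(x+y)=c(x)+c(y)\circ\theta_x$. Let $X_r,X_r'$ be independent and uniform in the centred box of radius $r$ in the group. Suppose that for some $K>0$,
$$\mathbb P(|c(X_r)-c(X_r')|\le K)\not\to0.$$
Then there are an invariant event $A$ of positive probability and a random variable $U$ such that, for each $x$, $c(x)=U\circ\theta_x-U$ almost surely on $A$.

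*Proof.* The operators $V_x\phi(\omega,t)=\phi(\theta_x\omega,t+c(x,\omega))$ form a unitary representation on $L^2(\mathbb P\otimes dt)$. For $\phi=\mathbf 1_{\{|t|\le K\}}$, the average of $V_x\phi$ over the box has squared norm
$$\mathbb E\big(2K-|c(X_r)-c(X_r')|\big)_+ .$$
By the mean ergodic theorem there is a nonzero invariant $\phi_0\in L^2$. Let $A$ be the event that $\phi_0(\omega,\cdot)\ne0$, and let $U$ be the least median of the finite measure $\phi_0(\omega,t)^2dt$. ∎

**Lemma 6.** Almost surely there is at most one line.

*Proof.* For a jointly stationary multigraph $\mathcal G$ on $\eta$ with finite degrees, let $\ell(\mathcal G)$ be its expected length per unit volume. By (L), $\ell(M_i)<\infty$. We claim that
$$\ell(\mathcal G)\ge\ell(M_i)\quad\text{if all degrees in $\mathcal G$ are odd.}\tag{5}$$
Let $E$ and $E'$ be the edges of $M_i$ and of $\mathcal G$ with both ends in $B_r$. Every point of $\partial E\oplus\partial E'$ has an edge leaving $B_r$, so the expected number of such points is $o(r^d)$. Also
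$$|E|=\mathrm m(\partial E)\le|E'|+\mathrm m(\partial E\oplus\partial E').$$
By (1) and Jensen's inequality the last term has expectation $o(r^d)$. This proves (5). In particular, $\ell(M_1)=\ell(M_2)$.

Suppose there are at least two lines with positive probability. Orient the lines and colour them red or blue by independent fair coins. Let $J$ be the set of vertices of red lines within distance $R$ of a vertex of a blue line. Fix $R$ so that $J$ has intensity $\rho>0$.

By mass transport, a line meeting $J$ meets it infinitely often in both directions. The shift to the next point of $J$ along the line preserves the Palm probability $\mathbb P_J$. Let $c_k$ be the signed length of the arc from the origin to the $k$-th next point of $J$. This defines a cocycle.

Fix $k\ge1$ and construct three sets of edges.

- Cut each line meeting $J$ at every $k$-th point of $J$, with an independent uniform phase. Let $E_1$ be the union of the resulting arcs that have negative signed length.
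- Join both ends of each such arc to their nearest blue vertices. Let $E_2$ be the multiset of these edges.
- On each blue line, exactly two edge sets have the same degree parities as $E_2$ at all vertices of that line. They are complementary. Choose one by a fair coin, and let $E_3$ be the union of the chosen sets.

Let $\mathcal G$ be $M_1\oplus E_1\oplus E_3$ with the edges $E_2$ added. All its degrees are odd. Given $\omega$, each edge of $M_1\oplus M_2$ lies in $E_3$ with probability $1/4$. Hence
$$0\le\ell(\mathcal G)-\ell(M_1)\le\frac\rho k\big(2R-\mathbb E_Jc_k^-\big)+\frac14\big(\ell(M_2)-\ell(M_1)\big).$$
So $\mathbb E_Jc_k^-\le2R$. Exchanging $M_1$ and $M_2$ gives $\mathbb E_Jc_k^+\le2R$.

These bounds hold for all $k$, so Lemma 5 applies. The values $U\circ\theta_v$, $v\in J$, then define stationary primitives on a family of lines that is nonempty with positive probability. This contradicts Lemma 4. ∎

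### 3.3 The case of one line

Let $I=\{M_1\ne M_2\}$. On $I$, let $\hat x$ be the vertex of the line nearest to $x\in\mathbb R^d$, with lexicographic tie-breaking. Put $e(x)=|x-\hat x|$, and let $a(x,y)$ be the signed length of the arc between $\hat x$ and $\hat y$. Off $I$ put $e=a=0$. By (4), on $I$,
$$f_1(x,y)\le a(x,y)+e(x)+e(y),\qquad f_2(x,y)\le-a(x,y)+e(x)+e(y).\tag{6}$$

Say that a random field $\Phi(x,y)$ is *tight on* an event $A$ if
$$\lim_{K\to\infty}\limsup_{r\to\infty}\mathbb P\big(A,\ |\Phi(X_r,X_r')|>K\big)=0.$$

**Lemma 7.** Let $\Phi=f_i+f_j$ in any state. Suppose that, on an event $A$,
$$\Phi(x,y)\le W+2e(x)+2e(y)\quad\text{for almost all }(x,y),$$
where $W$ is a finite random variable and $e$ is a finite stationary measurable field. These objects may be defined on an extension of the probability space. Then $\Phi$ is tight on $A$.

*Proof.* Let $\mathcal O$ be the set of $\omega$ for which
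$$\lim_{K\to\infty}\limsup_{r\to\infty}\ |B_r|^{-2}\,\big|\{(x,y)\in B_r^2:\Phi(x,y)>K\}\big|=0.$$
The ergodic theorem for $e$ shows that $A\subset\mathcal O$ almost surely. Fatou's lemma gives the required bound for the upper tail of $\Phi$ on $\mathcal O$.

For the lower tail, note that $|f^S-f|\le2\mathrm m(S)$, so $\mathcal O$ is invariant under $\omega\mapsto\omega^S$. Also $f^S(S)=-f(S)$. Thus (3) gives
$$\mathbb P\big(\mathcal O,\ \Phi(X_r,X_r')<-K\big)=|B_r|^{-2}\,\mathbb E\sum_{x\ne y\in\eta\cap B_r}\mathbf 1\{\mathcal O,\ \Phi(x,y)>K\}.$$
Group the sum by pairs of unit cubes. Since $\Phi$ is $2$-Lipschitz in each variable, the Cauchy–Schwarz inequality bounds the right side by
$$C\,\mathbb P\big(\mathcal O,\ \Phi(X_r,X_r')>K-4\sqrt d\big)^{1/2}.$$
The upper-tail bound completes the proof. ∎

**Lemma 8.**

(a) The fields $f_1+f_2$, $f_1-a$ and $f_2+a$ are tight on $I$.

(b) The field $f_1$ is not tight on any subevent of $I$ of positive probability.

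*Proof.* By (6) and Lemma 7, $f_1+f_2$ is tight on $I$. It is the sum of $f_1-a$ and $f_2+a$, each of which is bounded above by the tight field $e(x)+e(y)$. This proves (a).

For (b), condition on $I$ and orient the line by a fair coin. For any primitive $u$, the function $c(x)=u(\hat x)-u(\hat0)$ is a cocycle, and $|c(x)-c(y)|=|a(x,y)|$. If (b) failed, then by (a) Lemma 5 would apply to $c$. On the resulting event $A$, the primitive normalized by $u(\hat0)=U$ would be jointly stationary with $\omega$. This contradicts Lemma 4. ∎

**Proposition 9.** Let $\omega=(\eta,f_1,f_2)$ be a state, and let $Y$ be a marked point process jointly stationary with it. Suppose that
$$d_{TV}\big((\omega^{X_r\oplus X_r'},Y),(\omega,Y)\big)\to0\quad\text{as }r\to\infty.\tag{7}$$
Then $(\eta,Y,M_1)$ and $(\eta,Y,M_2)$ have the same law.

For empty $Y$, condition (7) is automatic. Indeed, by (3) the relevant density is $\nu(\nu-1)/|B_r|^2$, where $\nu=\#(\eta\cap B_r)$.

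*Proof.* **Step 1: insert two distant points.** Let $X,X',Z$ be independent uniform points of $B_r$, independent of $(\omega,Y)$, and let $S=X\oplus X'$. Put $\sigma=-1$ if $I$ holds and $\hat Z$ lies strictly between $\hat X$ and $\hat X'$ on the line. Otherwise put $\sigma=1$. Let
$$W=\mathbf 1_I\max\{(a-f_1)(X,X'),\ (-a-f_2)(X,X')\}+e(X)+e(X').$$
By Lemma 8(a), $W$ is tight as $r\to\infty$.

For each fixed $k$, the probability that $I$ holds and $\hat X$ is within $k$ steps of $\hat Z$ tends to zero. This is because $|X-Z|\to\infty$ in probability, while $e(X)$ and the largest distance from $Z$ to those $2k+1$ vertices have laws independent of $r$.

There are two consequences. First, of three distinct vertices exactly one lies between the others. By exchangeability,
$$\mathbf 1_I\,\mathbb E[\sigma\mid\omega,Y]\to\tfrac13\mathbf 1_I\quad\text{in }L^1.\tag{8}$$

Second, fix $z,w\in\mathbb R^d$ and put $x=Z+z$, $y=Z+w$. On $I$, outside an event of vanishing probability, the smallest arc containing $\hat Z,\hat x,\hat y$ contains neither $\hat X$ nor $\hat X'$. The symmetric difference of the arcs $[\hat X,\hat X']$ and $[\hat x,\hat y]$ then has signed length $a(X,X')+\sigma a(x,y)$. Applying (4) to it gives
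$$\begin{aligned}f_1^S(x,y)&\le\sigma a(x,y)+e(x)+e(y)+W,\\ f_2^S(x,y)&\le-\sigma a(x,y)+e(x)+e(y)+W.\end{aligned}\tag{9}$$

**Step 2: pass to a limit.** Along a subsequence,
$$\big(\theta_Z(\eta,Y,f_1,f_2,f_1^S,f_2^S),\ \sigma,\ W\big)$$
converges in law. Denote the limit by $(\eta,Y,f_1,f_2,f_3,f_4,\sigma,W)$.

The first four coordinates have the same law for every $r$. By Lusin's theorem, any finitely many Borel functions of them may therefore be included in the convergence. So in the limit, (9) holds on $I$ for almost all $(x,y)$, with $f_3,f_4$ in place of $f_1^S,f_2^S$.

By (7), and because $\theta_ZS$ leaves every bounded set,
$$(\eta,Y,f_3,f_4)\overset{d}{=}(\eta,Y,f_1,f_2).\tag{10}$$

Moreover, $(\eta,f_1,f_2,f_3,f_4)$ is a state. It is stationary because $Z$ is uniform in a growing box. Calibration follows from (10). Identity (3) holds before the limit, since for fixed $S$ the map $f\mapsto f^S$ commutes with every map $f\mapsto f^{x\oplus y}$.

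**Step 3: identify the new matchings.** We claim that, almost surely on $I$,
$$(M_3,M_4)=\begin{cases}(M_1,M_2)&\text{if }\sigma=1,\\(M_2,M_1)&\text{if }\sigma=-1.\end{cases}\tag{11}$$
Consider $A=I\cap\{\sigma=-1,\ M_3\ne M_2\}$. By (6), (9) and Lemma 7, $f_1+f_3$ is tight on $A$. By Lemma 8(a), applied to the pairs $(f_1,f_2)$ and $(f_2,f_3)$, so are $f_1+f_2$ and $f_2+f_3$. Hence
$$2f_1=(f_1+f_2)+(f_1+f_3)-(f_2+f_3)$$
is tight on $A$, and Lemma 8(b) gives $\mathbb P(A)=0$.

The other three equalities follow in the same way. They start from the tightness of $f_2+f_4$ on $I\cap\{\sigma=-1\}$, and of $f_2+f_3$ and $f_1+f_4$ on $I\cap\{\sigma=1\}$.

By (11), $I\subset\{M_3\ne M_4\}$. By (10) these events have equal probability. So $M_3=M_4$ almost surely off $I$.

**Step 4: conclude.** Let $\phi$ be a bounded Borel function of a triple $(\eta,Y,M)$. Let
$$\bar\phi=\limsup_{r\to\infty}|B_r|^{-1}\int_{B_r}\phi\circ\theta_x\,dx,\qquad \psi_i=\bar\phi(\eta,Y,M_i).$$
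The function $\bar\phi$ is translation invariant, so $\psi_1$ and $\psi_2$ are unaffected by $\theta_Z$. Using (10), Step 3 and (8) in turn,
$$\mathbb E(\psi_1-\psi_2)=\mathbb E(\psi_3-\psi_4)=\mathbb E[\sigma(\psi_1-\psi_2)]=\tfrac13\mathbb E(\psi_1-\psi_2).$$
So $\mathbb E\psi_1=\mathbb E\psi_2$. By the ergodic theorem, $\mathbb E\psi_i=\mathbb E\phi(\eta,Y,M_i)$. ∎

### 3.4 Finite-volume limits

For $i=1,2$, take a cube $Q_i$, a random finite set $\zeta_i$ outside it, and a point $o_i$ not in its interior. Let $Z_i$ be uniform in $Q_i$ and independent of $(\zeta_1,\zeta_2)$. Assume either that $Z_1,Z_2$ are independent, or that $Q_1=Q_2$ and $Z_1=Z_2$.

Translate $(Q_i,\zeta_i,o_i)$ by $-Z_i$, keeping the same names. With an independent unit-intensity Poisson process $\eta$ on $\mathbb R^d$, put
$$T_i=(\eta\cap Q_i)\cup\zeta_i,\qquad f_i(S)=F_{o_i}(T_i\oplus S)-F_{o_i}(T_i).$$
Let $M_i$ be a matching attaining $F_{o_i}(T_i)$, with lexicographic tie-breaking. Encode it by marking each point of $\eta\cap Q_i$ with the vector to its partner.

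**Lemma 10.** As the sides of the cubes tend to infinity, $(\eta,f_1,f_2,M_1,M_2)$ is tight. Every subsequential limit is a state together with its two matchings.

*Proof.* The space $\mathcal F$ is compact. By (L) and the uniform shift, the expected number of marks longer than $R$ in a fixed bounded set is $O(R^{-d})$ in the limit. This gives tightness, and shows that each limiting $M_i$ is a perfect matching of $\eta$.

The identities $f_i(\partial E)=-|E|$ for finite $E\subset M_i$ hold by optimality and pass to the limit. A fixed translation changes the joint law by $o(1)$ in total variation, so the limit is stationary.

Finally, inserting $x,y\in Q_1\cap Q_2$ into $\eta$ replaces $\omega$ by $\omega^{x\oplus y}$. The set $Q_1\cap Q_2$ covers any fixed bounded set with probability tending to one. The Mecke formula therefore gives (3) in the limit. ∎

*Proof of Theorem 3.* Given any two subsequential limits, Lemma 10 with independent shifts realizes them in one state. By Proposition 9 with empty $Y$, they have the same law. ∎

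## 4. Splitting into independent pieces

From now on $d\ge3$. Let $\Lambda$ be a cube of side $L$ and volume $n$, let $o$ be a corner of it, and write $F=F_o$. Let $\mathcal X_m$ be the first $m$ terms of a sequence of independent uniform points of $\Lambda$.

### 4.1 Smoothing

Inserting one point can change $F$ by an amount of order $L$. Averaging over additional random points removes this difficulty.

**Lemma 11.** For every finite $T$, every $x\in\Lambda$ and every $m\ge0$,
$$\big|\mathbb E[F(T\oplus\mathcal X_m\oplus x)-F(T\oplus\mathcal X_m)]\big|\le CL(m+1)^{-1/d}.$$

*Proof.* Put $g(T)=F(T\oplus x)-F(T)$. By (2), $|g|\le|x-o|$, which settles $m=0$. Also $g(T\oplus x)=-g(T)$ and $g(T\oplus o)=g(T)$. Hence
$$|g(T\oplus y)+g(T\oplus y')|\le2|y-x|+2|y'-o|.$$

Coupling distances by their quantiles, construct independent triples $(y_i,y_i',V_i)$, $i\le m$, with the following properties. The points $y_i,y_i'$ are each uniform in $\Lambda$, the variable $V_i$ is uniform in $[0,1]$, and
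$$|y_i-x|+|y_i'-o|\le CLV_i^{1/d}.$$
Form $\mathcal X_m$ by choosing $y_i$ or $y_i'$ with independent fair coins. Average first over the coin whose $V_i$ is smallest. This gives
$$|\mathbb Eg(T\oplus\mathcal X_m)|\le CL\,\mathbb E\min_iV_i^{1/d}\le CL(m+1)^{-1/d}.\qquad∎$$

Put $\Psi(m)=\mathbb EF(T\oplus\mathcal X_m)$. Reveal the points of $\mathcal X_m$ one at a time. By Lemma 11, the $i$-th martingale increment is at most $CL(m-i+1)^{-1/d}$ in absolute value. Since $d\ge3$, the Azuma–Hoeffding inequality gives
$$\log\mathbb E\,e^{\lambda(F(T\oplus\mathcal X_m)-\Psi(m))}\le C\lambda^2L^2m^{1-2/d}.\tag{12}$$
Summing Lemma 11 also gives, for $m'\ge1$,
$$|\Psi(m)-\Psi(m')|\le CL\big|m^{1-1/d}-m'^{\,1-1/d}\big|\le CL\,m'^{-1/d}|m-m'|.\tag{13}$$

Let $\Pi$ be a Poisson process of intensity $\delta\in(0,\frac12)$ on $\Lambda$, with $\mu=\delta n\ge1$. We claim that, uniformly in $T$,
$$\log\mathbb E\,e^{\lambda(F(T\oplus\Pi)-\mathbb EF(T\oplus\Pi))}\le C\delta^{1-2/d}n\lambda^2\qquad\text{for }|\lambda|\le\tfrac12\delta^{1/d}.\tag{14}$$
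Let $\nu=\#\Pi$ and $t=\lambda\delta^{-1/d}$, and suppose $|t|\le1$. By (12) and the bound $\nu^{1-2/d}\le\mu^{-2/d}(\mu+\nu)$,
$$\mathbb Ee^{\lambda(F(T\oplus\Pi)-\Psi(\nu))}\le\mathbb Ee^{Ct^2(\mu+\nu)}\le e^{C't^2\mu}.$$
By symmetrization and (13) with $m'=\lceil\mu\rceil$,
$$\mathbb Ee^{\lambda(\Psi(\nu)-\mathbb E\Psi(\nu))}\le\mathbb E\cosh\big(Ct(\nu-\lceil\mu\rceil)\big)\le e^{C't^2\mu}.$$
The Cauchy–Schwarz inequality now gives (14).

### 4.2 The surroundings do not affect the fluctuations

Fix $\delta\in(0,\frac12)$ and let $Q=[0,r)^d$. A *block function* is a function of finite sets $T\subset Q$ of the form
$$G(T)=\mathbb EF_o(T\oplus\Pi\oplus\zeta).$$
Here $\Lambda\supset Q$ is any cube with corner $o$, and $\Pi$ is Poisson of intensity $\delta$ on $\Lambda$. The set $\zeta\subset\Lambda\setminus Q$ is random, independent of $\Pi$, and has finite expected size.

Write $D_xG(T)=G(T\oplus x)-G(T)$. There is $K=K(d,\delta)$ such that, for $x\in Q$, any cube $B\subset Q$, and $U$ uniform in $B$,
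$$|D_xG(T)|\le K,\qquad|\mathbb ED_xG(T\oplus U)-D_xG(T)|\le K|B|^{-1/2}.\tag{15}$$

To see this, split $\Pi$ into independent processes $\Pi_1,\Pi_2$ of intensity $\delta/2$. Average over $\Pi_2$ and $\zeta$, using Lemma 11 and $\mathbb E(1+\#\Pi_2)^{-1/d}\le(\delta n/2)^{-1/d}$. This gives $D_xG(T)=\mathbb E\gamma(T\oplus\Pi_1)$ for a function $\gamma$ with $|\gamma|\le C\delta^{-1/d}$. The law of $\Pi_1\oplus U$ has density $\#(\Pi_1\cap B)/(\delta|B|/2)$ with respect to that of $\Pi_1$. Both bounds follow.

**Proposition 12.** Let $\xi$ be a Poisson process of intensity $1-\delta$ on $Q$. As $r\to\infty$,
$$\sup_{G_1,G_2}\operatorname{Var}\big(G_1(\xi)-G_2(\xi)\big)=o(r^d),$$
where the supremum is over all pairs of block functions.

*Proof.* Take any sequence of pairs with $r\to\infty$. Put $H=G_1-G_2$ and $h_T(x)=H(T\oplus x)$. The function $h_T$ is $2$-Lipschitz.

**Step 1.** We show that
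$$r^{-d}\,\mathbb E\int_Q|\nabla h_\xi|^2\to0.\tag{16}$$
Use the same process $\Pi\cap Q$ for both block functions. Together with $\xi$, it forms a unit-intensity Poisson process in $Q$. Regard all other points as the exterior sets of §3.4, and let $M_1,M_2$ be the corresponding minimum matchings.

If $x$ has partner $p$ in a minimum matching for $T\oplus x$, then
$$F(T\oplus z)\le F(T\oplus x)+|z-p|-|x-p|\quad\text{for all }z.$$
So the gradient of $z\mapsto F(T\oplus z)$ at $x$, when it exists, is $(x-p)/|x-p|$. Let $\mathbf n_i(x)$ be this unit vector for $M_i$.

By Rademacher's theorem, Fubini's theorem and dominated convergence, almost surely for every $x\in\xi$,
$$Y_x:=\nabla h_{\xi\setminus\{x\}}(x)=\mathbb E[\mathbf n_1(x)-\mathbf n_2(x)\mid\xi].$$
The Mecke formula gives
$$(1-\delta)\,\mathbb E\int_Q|\nabla h_\xi|^2=\mathbb E\sum_{x\in\xi}Y_x\cdot\big(\mathbf n_1(x)-\mathbf n_2(x)\big).\tag{17}$$

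Shift everything by a uniform point of $Q$. By Lemma 10, every subsequence has a further subsequence converging to a state, jointly with the marked process $Y=\{(x,Y_x):x\in\xi\}$, whose marks are bounded.

We check (7) for this limit. Adding two uniform points of a fixed box $B_\rho$ to $\Pi$ does not change $Y$. It changes the law of $\Pi$ by at most $C(\delta|B_\rho|)^{-1/2}$ in total variation. Total variation bounds pass to weak limits, so (7) holds.

Let $\chi$ be continuous, with compact support and integral one. The right side of (17), divided by $r^d$, converges along the subsequence to
$$\mathbb E\sum_x\chi(x)\,Y_x\cdot\big(\mathbf n_1(x)-\mathbf n_2(x)\big),$$
computed in the limit. By Proposition 9 this is zero. This proves (16).

**Step 2.** Fix $R\ge1$ and partition $Q$ into equal cubes $B$ with side between $R$ and $2R$. Let
$$O_B(T)=\sup_{x,y\in B}|h_T(x)-h_T(y)|.$$
Morrey's inequality and the bound $|\nabla h_T|\le2$ give $O_B(T)^{d+1}\le C_R\int_B|\nabla h_T|^2$. By (16), the average over $B$ of $\|O_B(\xi)\|_2$ tends to zero.

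For $x,y\in B$, using $T=T\oplus y\oplus y$,
$$D_xH(T)+D_xH(T\oplus y)=[h_T(x)-h_T(y)]+[h_{T\oplus y}(x)-h_{T\oplus y}(y)].$$
Average over $y=U$ and apply (15). For $x\in B$ we obtain
$$2\,\mathbb E|D_xH(\xi)|\le\mathbb EO_B(\xi)+\mathbb EO_B(\xi\oplus U)+2KR^{-d/2}.$$
By the Mecke formula and Cauchy–Schwarz, $\mathbb EO_B(\xi\oplus U)\le C\|O_B(\xi)\|_2$. Therefore
$$\limsup_{r\to\infty}r^{-d}\int_Q\mathbb E|D_xH(\xi)|\,dx\le KR^{-d/2}.$$
Since $R$ is arbitrary and $|D_xH|\le2K$, the Poincaré inequality gives $\operatorname{Var}H(\xi)=o(r^d)$. ∎

### 4.3 The splitting

Let $\Lambda=[0,L]^d$, let $\eta$ be a unit-intensity Poisson process on it, and write $F=F(\eta)$.

**Proposition 13.** For every $\varepsilon>0$ there are $r,\lambda_0,n_0>0$ and a function $\Gamma$ on finite subsets of $[0,r)^d$, with $|\Gamma(T)|\le C_\varepsilon(1+\#T)$, such that
$$F-\mathbb EF=\sum_Q\Gamma_Q+\mathcal R,\qquad\log\mathbb Ee^{\lambda\mathcal R}\le\varepsilon n\lambda^2\quad(|\lambda|\le\lambda_0,\ n\ge n_0).$$
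The sum is over the cubes $Q$ of the grid $r\mathbb Z^d$ contained in $\Lambda$, and $\Gamma_Q$ is $\Gamma$ evaluated on the translate of $\eta\cap Q$. The variables $\Gamma_Q$ are independent, identically distributed and centred.

*Proof.* Write $\eta=\xi\cup\Pi$, with independent parts of intensities $1-\delta$ and $\delta$. By (14), we can fix $\delta$ so that $\mathcal R_1=F-\mathbb E[F\mid\xi]$ satisfies
$$\log\mathbb Ee^{\lambda\mathcal R_1}\le\varepsilon n\lambda^2$$
for small $\lambda$ and large $n$. Then fix $r$ so that the supremum in Proposition 12 is at most $\varepsilon r^d$. Fix one block function $G_*$.

Reveal $\xi$ one grid cell at a time, and let $\Delta_j$ be the martingale increments of $\mathbb E[F\mid\xi]$. Suppose the cell $Q_j$ is contained in $\Lambda$. Given the past, $\Delta_j$ is then a centred block function of $\xi\cap Q_j$, up to translation. Its exterior set $\zeta$ consists of the revealed points and an independent copy of the points in later cells. Put
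$$\Delta_j'=\Delta_j-\big(G_*(\xi\cap Q_j)-\mathbb EG_*(\xi\cap Q_j)\big).$$
The conditional variance of $\Delta_j'$ is at most $\varepsilon r^d$.

For the $O((L/r)^{d-1})$ incomplete cells put $\Delta_j'=\Delta_j$. Their conditional variances are at most $K^2r^d$, by the Poincaré inequality and the first bound in (15), whose proof does not use the shape of the cell.

In all cases $|\Delta_j'|\le2K(\#(\xi\cap Q_j)+r^d)$. Taylor expansion therefore gives, for $|\lambda|\le1$,
$$\log\mathbb E[e^{\lambda\Delta_j'}\mid\text{past}]\le\tfrac12\lambda^2\operatorname{Var}(\Delta_j'\mid\text{past})+C_{r,\delta}|\lambda|^3.$$
Hence $\mathcal R_2=\sum_j\Delta_j'$ also satisfies $\log\mathbb Ee^{\lambda\mathcal R_2}\le\varepsilon n\lambda^2$ for small $\lambda$ and large $n$.

We have written $F-\mathbb EF$ as the sum of the centred $G_*(\xi\cap Q_j)$ and $\mathcal R_1+\mathcal R_2$. Take the conditional expectation of this identity given $\eta$. The inequalities of Jensen and Cauchy–Schwarz give the assertion with $4\varepsilon$ in place of $\varepsilon$. ∎

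## 5. Proofs of Theorems 1 and 2

### 5.1 Exponential moments

Fix $b=(b_1,b_2)$ and let $X=b_1(F-\mathbb EF)+b_2(N-n)$. The count $N$ is additive over cells, and the incomplete cells have total volume $o(n)$. So Proposition 13 gives, for every $\varepsilon>0$, a decomposition $X=\Sigma+\mathcal R$ with two properties.

- For small $\lambda$ and large $n$, $\log\mathbb Ee^{\lambda\mathcal R}\le\varepsilon n\lambda^2$.
- $\Sigma$ is a sum of $(1+o(1))n/r^d$ independent copies of one centred variable with exponential moments. Thus $(n\lambda^2)^{-1}\log\mathbb Ee^{\lambda\Sigma}$ has a finite limit $q_\varepsilon$ as $n\to\infty$ and $\lambda\to0$.

We apply the two-sided Hölder inequality of [15, §1]. For $p>1$,
$$\log\mathbb Ee^{\lambda X}\le\frac1p\log\mathbb Ee^{p\lambda\Sigma}+\frac{p-1}p\log\mathbb Ee^{p\lambda\mathcal R/(p-1)},$$
$$\log\mathbb Ee^{\lambda X}\ge p\log\mathbb Ee^{\lambda\Sigma/p}-(p-1)\log\mathbb Ee^{-\lambda\mathcal R/(p-1)}.$$
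Let $\overline q$ and $\underline q$ be the upper and lower limits of $(n\lambda^2)^{-1}\log\mathbb Ee^{\lambda X}$. Then
$$\overline q\le pq_\varepsilon+\frac{p\varepsilon}{p-1}<\infty,\qquad \underline q\ge\frac{q_\varepsilon}p-\frac\varepsilon{p-1}.$$
So $\overline q\le p^2\underline q+\varepsilon(p^2+p)/(p-1)$. Letting $\varepsilon\to0$ and then $p\to1$ shows that the limit $q(b)$ exists.

Sending $\lambda\to0$ first gives $2q(b)=\lim\operatorname{Var}(X)/n$. Hence
$$2q(b)=\tau^2b_1^2+(\alpha b_1+b_2)^2,$$
where
$$\alpha=\lim\frac{\operatorname{Cov}(F,N)}n,\qquad\tau^2=\lim\frac{\operatorname{Var}(F-\alpha N)}n.$$

By scaling, $w(n)=\mathbb EF/L$ is the mean length for a Poisson process of intensity $n$ in the unit cube. Differentiating the Poisson weights gives
$$w'(n)=\frac{\operatorname{Cov}(F/L,N)}n=(\alpha+o(1))n^{-1/d}.$$
Since $w(n)\sim\beta_dn^{1-1/d}$, we get $\alpha=(1-1/d)\beta_d>0$.

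### 5.2 Positivity of $\tau$

Let $h=\alpha/\sqrt d$ and $v=h^d$, and let $L\to\infty$ through multiples of $h$. Partition $\Lambda$ into cubes $B$ of side $h$, with point counts $N_B$. Put
$$V_B=(N_B-v)^2-N_B,\qquad V=\sum_BV_B.$$
Then $\mathbb EV=0$, $\operatorname{Cov}(N,V)=0$ and $\operatorname{Var}V=2vn$. By the Mecke formula,
$$\operatorname{Cov}(F,V_B)=\iint_{B^2}\mathbb E[F(\eta\oplus x\oplus y)-F(\eta)]\,dx\,dy-2v\operatorname{Cov}(F,N_B).$$
By (2) the integrand is at most $\sqrt d\,h=\alpha$. Summing over $B$ gives $\operatorname{Cov}(F,V)\le-(\alpha+o(1))vn$. By Cauchy–Schwarz,
$$\tau^2\ge\liminf\frac{\operatorname{Cov}(F-\alpha N,V)^2}{n\operatorname{Var}V}\ge\frac{\alpha^2v}2>0.$$
This completes the proof of Theorem 2. ∎

### 5.3 A fixed number of points

We condition the Poisson count to lie in a short window, as in [13]. Let $F_m=F(\mathcal X_m)$, and let $N$ be an independent Poisson variable of mean $n$. Then $F_N$ is the Poisson matching length. For even $n$, $F_n$ has the law of $n^{1/d}\mathsf M_n$.

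Let $0<\delta<\frac14$ with $\delta n\ge1$, and let $1\le c\le\sqrt n$. Put $A=\{|N-n|\le\delta c\sqrt n\}$. This event is independent of $F_n$.

Condition on $N$ and on the first $\lfloor(1-2\delta)n\rfloor$ points. On $A$, each of $F_N$ and $F_n$ involves between $\delta n$ and $4\delta n$ further points. So (12) and (13) give, for $t>0$,
$$\mathbb P\left(\frac{|F_N-F_n|}{c\sqrt n}>C\delta^{1-1/d}+t\ \Big|\ A\right)\le4\exp\left(-\frac{c^2t^2}{C\delta^{1-2/d}}\right).\tag{18}$$

**Normal limit and variance.** Take $c=1$. Theorem 2 with $\lambda=n^{-1/2}$ shows that
$$n^{-1/2}(F_N-\mathbb EF_N,\ N-n)\Rightarrow(\tau\mathcal N_1+\alpha\mathcal N_2,\ \mathcal N_2),$$
where $\mathcal N_1,\mathcal N_2$ are independent standard normal variables. Conditionally on $A$, the first coordinate converges to $\tau\mathcal N_1+\alpha\mathcal N_2$ conditioned on $|\mathcal N_2|\le\delta$. Using (18) and letting $\delta\to0$ gives
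$$n^{-1/2}(F_n-\mathbb EF_N)\Rightarrow\tau\mathcal N_1.$$

By (12), the variables $n^{-1/2}(F_n-\mathbb EF_n)$ are uniformly sub-Gaussian. It follows that $n^{-1/2}(\mathbb EF_n-\mathbb EF_N)$ is bounded, and then that moments converge in the last display. Thus $\mathbb EF_n-\mathbb EF_N=o(\sqrt n)$ and $\operatorname{Var}F_n\sim\tau^2n$. This proves parts 1 and 2 of Theorem 1.

**Moderate deviations.** Take $c=c_n$, so that $\mathbb P(A)\to1$. Apply Theorem 2 with $\lambda=c_n/\sqrt n$. By the Gärtner–Ellis theorem,
$$(W_n',N_n')=\frac{(F_N-\mathbb EF_N,\ N-n)}{c_n\sqrt n}$$
satisfies a large deviation principle with speed $c_n^2$ and rate function
$$\frac{(x-\alpha y)^2}{2\tau^2}+\frac{y^2}2.$$

Put $W_n=(F_n-\mathbb EF_n)/(c_n\sqrt n)$ and fix $t>0$. For small $\delta$ and large $n$, (18) gives
$$\mathbb P(W_n'\ge\tau+2t,\ A)-\epsilon_n\le\mathbb P(W_n\ge\tau)\,\mathbb P(A)\le\mathbb P(W_n'\ge\tau-2t,\ A)+\epsilon_n,$$
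where $\epsilon_n$ is the right side of (18). Since $d\ge3$, its exponential rate $t^2/(C\delta^{1-2/d})$ tends to infinity as $\delta\to0$.

Now $A=\{|N_n'|\le\delta\}$. Let $n\to\infty$, then $\delta\to0$, then $t\to0$. We obtain $c_n^{-2}\log\mathbb P(W_n\ge\tau)\to-\frac12$. The lower tail is treated in the same way. This proves part 3 and completes the proof of Theorem 1. ∎
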